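\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\La}{\Lambda}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Auslander-Reiten components of tame algebras}
\author{Claude}
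\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every stable Auslander-Reiten component of a tame algebra has as its tree class a Dynkin or Euclidean diagram, or $A_\infty$, $A_\infty^\infty$ or $D_\infty$. If the algebra is self-injective, then every component of tree class $A_\infty$ is a tube. This extends a theorem of Erdmann and Skowro\'nski and answers a question of theirs. The proofs rest on a bound for the growth of Auslander-Reiten translates. The same bound shows that modules over tame self-injective algebras have complexity at most two, and it proves Brenner's conjecture on the middle terms of almost split sequences.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Auslander-Reiten quivers of tame algebras. Throughout, algebras are basic and finite-dimensional over an algebraically closed field $K$ of any characteristic, and algebras of finite type count as tame.

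For group algebras, Webb \cite{W} proved that the tree class of a stable Auslander-Reiten component is a finite or infinite Dynkin diagram, or is Euclidean. The usual way to obtain such a result is through the subadditive functions of \cite{HPR}, and this needs a supply of periodic modules. Erdmann and Skowro\'nski constructed such modules for tame symmetric algebras with a 2-regular Gabriel quiver, and obtained the same list of tree classes for them \cite[Theorem 1.2]{ES}. They also asked whether, for a tame symmetric algebra, a component of tree class $A_\infty$ has to be a tube. Kerner and Zacharia \cite{KZ} found the same list for those components of a self-injective algebra which contain a module of finite complexity.

Our first main result removes the hypotheses on the quiver and on symmetry, and it answers the question.

\begin{theorem}\label{thm:1}
Assume $\La$ is a tame algebra and $\cC$ is a component of its stable Auslander-Reiten quiver.
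\begin{itemize}
\item[(i)] The tree class of $\cC$ is Dynkin, Euclidean, $A_\infty$, $A_\infty^\infty$ or $D_\infty$.
\item[(ii)] If $\La$ is self-injective and $\cC$ has tree class $A_\infty$, then $\cC$ is a tube.
\end{itemize}
\end{theorem}

We do not construct periodic modules. Instead we bound the growth of the Auslander-Reiten translation $\tau$.

\begin{theorem}\label{thm:2}
Assume $\La$ is tame and $M$ is an indecomposable $\La$-module.
\begin{itemize}
\item[(i)] We have $\dim\tau^nM=O(n^2)$ as $n\to\pm\infty$.
\item[(ii)] If $\La$ is self-injective then $\dim\tau^nM=O(|n|)$. Hence every $\La$-module has complexity at most two.
\end{itemize}
\end{theorem}

The bound on the complexity was stated by Rickard \cite[Theorem 2]{Ri}, but his proof has a gap (see \cite{FW}). It has since been proved for finite group schemes \cite{Fa}, and under finite generation hypotheses on cohomology \cite{BS,FW}. The Klein four group in characteristic 2 shows that it is best possible.

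Brenner conjectured that over a tame algebra the middle term of an almost split sequence has at most five indecomposable summands. This is known for algebras of finite type \cite{BB}, for sequences whose end term lies on an oriented cycle of the Auslander-Reiten quiver \cite{L}, and for cycle-finite algebras \cite{PT,MPS}. Theorem \ref{thm:2} gives it in general.

\begin{theorem}\label{thm:3}
Assume $\La$ is tame. Then the middle term of an almost split sequence of $\La$-modules has at most five indecomposable summands. If it has five, then one of them is projective and injective.
\end{theorem}

One would like to have parts (ii) of Theorems \ref{thm:1} and \ref{thm:2} for algebras which are not self-injective, the former for regular components (those without projective or injective modules). We obtain this when there are no loops. We do not know whether it holds for algebras which have loops and are not self-injective.

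\begin{theorem}\label{thm:4}
Assume $\La$ is tame and its Gabriel quiver has no loops. Then $\dim\tau^nM=O(|n|)$ for each indecomposable module $M$, and each regular component of tree class $A_\infty$ is a tube.
\end{theorem}

The basis for all this is Theorem \ref{thm:soc}, which compares the socles of $M$ and $\tau M$. We prove it by counting modules together with an endomorphism. This device goes back to Kac \cite{Ka}, and the bound on the number of parameters of a tame algebra which we use is classical (see \cite{P}). For Theorem \ref{thm:1}(ii) we show that a component $\bZ A_\infty$ would contain $2^j$ modules of dimension $O(j^2)$ whose spaces of self-extensions have a fixed dimension. On the other hand, the number of such modules is polynomial in their dimension. This second step uses a finiteness theorem of Chen, Chen, Wen and Xia \cite{CCWX}, for which we include a proof.

The paper is arranged as follows. Section 2 fixes notation and contains two dimension counts. In Section 3 we compare socles and prove Theorem \ref{thm:2}. In Section 4 we deduce Theorem \ref{thm:1}(i) and Theorem \ref{thm:3}. Section 5 counts modules with few self-extensions, and Section 6 completes the proof of Theorem \ref{thm:1}. Section 7 deals with algebras without loops. General references for Auslander-Reiten theory are \cite{ARS} and \cite[Chapter 4]{Be}.

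\section{Preliminaries}

\subsection{The setup}
Let $\La$ be an algebra with radical $J$ and with $r$ simple modules. Modules are finite-dimensional right modules. We write $|M|=\dim_KM$ and $s(M)=|\soc M|$, and we write $\hom$ and $\ext$ for the dimensions of $\Hom_\La$ and $\Ext^1_\La$. We often use that
$$|M|\le|\La|\,s(M)\qquad\text{and}\qquad(\rad\End M)^{|M|}=0.$$
Let $\Omega$ be the kernel of a projective cover of $M$. Then $\soc\tau M\cong\Omega/\Omega J$, so for a simple module $S$ we have
\begin{equation}\label{eq:soc}
\hom(S,\tau M)=\hom(\Omega,S)=\ext(M,S).
\end{equation}

The algebra $\La$ is \emph{tame} if for each $d$ there are finitely many $K[x]$-$\La$-bimodules, free of rank $d$ over $K[x]$, such that every indecomposable module of dimension $d$ is a specialization of one of them. Then $\La^{\rm op}$ and the factor algebras of $\La$ are tame as well. We need two properties of tame algebras. The first follows from the definition by taking direct sums, and the second is due to Crawley-Boevey \cite[Theorem D]{CB}.
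\begin{itemize}
\item[(T1)] For each $d$ there is a variety $\cT$ with $\dim\cT\le d$ and an algebraic family $(M_x)_{x\in\cT}$ of module structures on $K^d$ which contains every module of dimension $d$, up to isomorphism.
\item[(T2)] In each dimension, only finitely many indecomposable modules $M$ satisfy $M\not\cong\tau M$.
\end{itemize}
Varieties need not be irreducible. We apply the theorem on the dimension of fibres to constructible sets without further comment.

\subsection{Nilpotent operators}
Let $t$ be a nilpotent operator on a finite-dimensional space $W$. The \emph{type} of $W$ is the partition $\lambda=(\lambda_1,\lambda_2,\dots)$, where $\lambda_i$ is the number of Jordan blocks of size at least $i$. On a linear space of nilpotent operators, the type is constant on the dense open set where all powers have maximal rank. We call this the \emph{generic type}.

\begin{lemma}\label{lem:type}
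Assume $W$ has type $\lambda$, and let $\kappa$ be a partition. Then $W$ has an invariant subspace of type $\kappa$ if and only if $\kappa_i\le\lambda_i$ for all $i$. If so, then these subspaces form a constructible set of dimension $\sum_i\kappa_i(\lambda_i-\kappa_i)$. The same holds for the invariant subspaces $L$ such that $W/L$ has type $\kappa$.
\end{lemma}

\begin{proof}
The condition is necessary since $\lambda_i=\dim(t^{i-1}W\cap\ker t)$. If it holds, then the $j$-th largest block of $\kappa$ embeds into the $j$-th largest block of $\lambda$. Let $W'$ have type $\kappa$. The injective maps form an open subset of $\Hom_{K[t]}(W',W)$, which has dimension $\sum\kappa_i\lambda_i$. Two of them have the same image precisely when they differ by an element of $\Aut_{K[t]}(W')$, which has dimension $\sum\kappa_i^2$. The last part follows by duality.
\end{proof}

\subsection{Submodules with an endomorphism}
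For a projective module $P$, let $\cI_d(P)$ be the variety of pairs $(\gamma,L)$, where $L$ is a submodule of $P$ of codimension $d$, and $\gamma\in\End P$ satisfies $\gamma L\subseteq L$.

\begin{lemma}\label{lem:inertia}
Assume $\La$ is tame. Then $\dim\cI_d(P)\le\dim\End P+d$.
\end{lemma}

\begin{proof}
Take $\cT$ as in (T1). Consider the triples $(x,\gamma,L)$ with $x\in\cT$ and $(\gamma,L)\in\cI_d(P)$, such that $L$ is the kernel of an epimorphism $P\to M_x$. They form a constructible set which maps onto $\cI_d(P)$.

Fix $x$. Any two epimorphisms $P\to M_x$ differ by an automorphism of $P$, so the possible $L$ form at most one orbit under $\Aut P$. For each $L$, the possible $\gamma$ form an algebra whose group of units is the stabilizer of $L$. Hence the fibre over $x$ has dimension at most $\dim\Aut P=\dim\End P$.
\end{proof}

\section{The socle of an Auslander-Reiten translate}

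In this section $\La$ is tame.

\subsection{Notation}\label{ssec:not}
Let $M$ be the direct sum of $k$ pairwise non-isomorphic indecomposable modules. Let $P\to M$ be a projective cover with kernel $\Omega$, and put
$$R=\{\gamma\in\End P\mid\gamma\Omega\subseteq\Omega\},\qquad\fr=\rad R.$$
The map $R\to\End M$ is onto, and its kernel $\Hom(P,\Omega)$ is nilpotent. Hence $\fr$ maps onto $\rad\End M$, and $R/\fr\cong K^k$. For $b\ge1$, the endomorphisms of $P^b$ which preserve $\Omega^b$ form the matrix algebra $M_b(R)$. Its nilpotent ideal $M_b(\fr)$ has codimension $kb^2$.

Fix a simple module $S$, with annihilator $\fm$. For a submodule $L$ of $P^b$ let $(L:\fm)=\{p\in P^b\mid p\fm\subseteq L\}$. Since $\La/\fm=K$, each subspace between $L\fm$ and $L$, or between $L$ and $(L:\fm)$, is a submodule. We consider the $R$-modules
$$U=\Omega/\Omega\fm\cong\Ext^1_\La(M,S)^*\qquad\text{and}\qquad V=(\Omega:\fm)/\Omega\cong\Hom_\La(S,M).$$
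By \eqref{eq:soc} their dimensions are $u=\hom(S,\tau M)$ and $v=\hom(S,M)$.

\begin{lemma}\label{lem:count}
Let $O$ be a dense open subset of $M_b(\fr)$, and let $\cX$ be a constructible subset of $\cI_d(P^b)$. Assume the following.
\begin{itemize}
\item[(a)] For each $\gamma\in O$, the set $\{L\mid(\gamma,L)\in\cX\}$ is non-empty, of dimension at least $e$.
\item[(b)] For each $(\gamma,L)\in\cX$, the set
$$\Sigma(\gamma,L)=\{g\Omega^b\mid g\in\Aut P^b,\ (g^{-1}\gamma g,g^{-1}L)\in\cX\}$$
has dimension at most $e'$.
\end{itemize}
Then $e-e'\le kb^2+b|P|$.
\end{lemma}

\begin{proof}
Let $G=\Aut P^b$, and consider the map
$$G\times\cX\to\cI_d(P^b),\qquad(g,\gamma,L)\mapsto(g\gamma g^{-1},gL).$$
It is $G$-equivariant, so each non-empty fibre is isomorphic to the fibre over some $(\gamma,L)\in\cX$. This fibre can be identified with the set of $g\in G$ such that $(g^{-1}\gamma g,g^{-1}L)\in\cX$. It maps to $\Sigma(\gamma,L)$ by $g\mapsto g\Omega^b$, and each fibre of this map lies in a coset of the group of units of $M_b(R)$. By Lemma \ref{lem:inertia} we get
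$$\dim G+\dim\cX\le(\dim G+d)+\dim M_b(R)+e'.$$
Now use that $\dim\cX\ge\dim M_b(\fr)+e$ and $d\le b|P|$.
\end{proof}

\subsection{The main inequality}

\begin{theorem}\label{thm:soc}
Assume $\La$ is tame, $M$ is a direct sum of $k$ pairwise non-isomorphic indecomposable modules, and $S$ is simple. Let $\ell\ge1$.
\begin{itemize}
\item[(i)] If $(\rad\End M)^\ell$ annihilates $\Ext^1_\La(M,S)$, then
$$\hom(S,\tau M)-\hom(S,M)\le2\sqrt{k\ell}.$$
\item[(ii)] If $(\rad\End M)^\ell$ annihilates $\Hom_\La(S,M)$, then
$$\hom(S,M)-\hom(S,\tau M)\le2\sqrt{k\ell}.$$
\end{itemize}
In particular, if $(\rad\End M)^\ell=0$ then $|s(\tau M)-s(M)|\le2r\sqrt{k\ell}$.
\end{theorem}

\begin{proof}
(i) Fix integers $a\ge0$ and $b\ge1$. Let $\mu$ be the generic type of $M_b(\fr)$ on $U^b$, and let $O$ be the open set where it is attained. Then $\sum\mu_i=bu$, and $\mu_i=0$ for $i>\ell$. Define a partition $\kappa$ by $\kappa_i=\min(a,\mu_i)$.

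Let $\cX$ be the set of pairs $(\gamma,L)$ such that $\gamma\in O$, the subspace $L$ is $\gamma$-invariant with $\Omega^b\fm\subseteq L\subseteq\Omega^b$, and $\Omega^b/L$ has type $\kappa$. By Lemma \ref{lem:type}, condition (a) of Lemma \ref{lem:count} holds with
$$e=\sum_i\kappa_i(\mu_i-\kappa_i)\ \ge\ \sum_{i=1}^{\ell}a(\mu_i-a)=abu-\ell a^2.$$

Let $(\gamma,L)\in\cX$ and $\Omega'\in\Sigma(\gamma,L)$. Then $\Omega'$ is $\gamma$-invariant, we have $L\subseteq\Omega'\subseteq(L:\fm)$, and $\Omega'/L$ has type $\kappa$. Let $\lambda$ be the type of $\gamma$ on $(L:\fm)/L$, so that $\lambda_i\ge\kappa_i$. Since $(L:\fm)\subseteq(\Omega^b:\fm)$, we have $\sum(\lambda_i-\kappa_i)\le bv$. Lemma \ref{lem:type} gives
$$\dim\Sigma(\gamma,L)\le\sum_i\kappa_i(\lambda_i-\kappa_i)\le abv.$$
By Lemma \ref{lem:count} it follows that
\begin{equation}\label{eq:ab}
ab(u-v)-\ell a^2\le kb^2+b|P|.
\end{equation}
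Take $a=\lfloor b\sqrt{k/\ell}\rfloor$, divide by $b^2$ and let $b\to\infty$. This gives $(u-v)\sqrt{k/\ell}\le2k$, as required.

(ii) Now let $\mu$ be the generic type on $V^b$, and define $O$ and $\kappa$ as before. Let $\cX$ consist of the pairs $(\gamma,L)$ with $\gamma\in O$ such that $L$ is $\gamma$-invariant, $\Omega^b\subseteq L\subseteq(\Omega^b:\fm)$, and $L/\Omega^b$ has type $\kappa$. As above, $e\ge abv-\ell a^2$.

An element $\Omega'$ of $\Sigma(\gamma,L)$ is a $\gamma$-invariant subspace between $L\fm$ and $L$ such that $L/\Omega'$ has type $\kappa$. Since $L\fm\supseteq\Omega^b\fm$, the space $L/L\fm$ has dimension at most $\sum\kappa_i+bu$. Hence $\dim\Sigma(\gamma,L)\le abu$, and we get \eqref{eq:ab} with $u$ and $v$ interchanged.
\end{proof}

Equality holds in (i) for the Kronecker algebra, with $S$ simple projective, $M$ indecomposable preinjective and $k=\ell=1$.

\subsection{The proof of Theorem \ref{thm:2}}
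We will use twice the following observation on real numbers $x,y,C\ge0$:
\begin{equation}\label{eq:sqrt}
\text{if }\ y-x\le C\sqrt y\quad\text{then}\quad\sqrt y\le\sqrt x+C.
\end{equation}
It is enough to consider $n\ge0$, since the other case is the same statement for $\La^{\rm op}$. We may assume that all $\tau^nM$ are non-zero. Let $s_n=s(\tau^nM)$.

(i) By \eqref{eq:soc} the space $\Ext^1_\La(\tau^nM,S)$ has dimension at most $s_{n+1}$. So Theorem \ref{thm:soc}(i) applies to $\tau^nM$ with $k=1$ and $\ell=s_{n+1}$. Summing over $S$ gives $s_{n+1}-s_n\le2r\sqrt{s_{n+1}}$. By \eqref{eq:sqrt} we have $\sqrt{s_n}\le\sqrt{s_0}+2rn$, and $|\tau^nM|\le|\La|s_n$.

(ii) Let $\La$ be self-injective. Then $\tau$ is an equivalence of the stable module category, so the stable endomorphism algebras of the $\tau^nM$ all have the same Loewy length $\ell$. The action of $\End\tau^nM$ on $\Ext^1_\La(\tau^nM,S)$ factors through this algebra. Hence $s_n\le s_0+2rn\sqrt\ell$. Finally, $\tau$ is the composite of the second syzygy with the Nakayama functor, which preserves dimensions. So the dimensions of the syzygies of $M$ grow at most linearly. \qed

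\section{Tree classes and middle terms}

\subsection{Stable components}
The stable Auslander-Reiten quiver is the full subquiver on the indecomposable modules $M$ with $\tau^nM\ne0$ for all $n\in\bZ$. By Riedtmann's structure theorem (see \cite[4.15]{Be} and \cite{HPR}), a component $\cC$ is isomorphic to $\bZ T/\Pi$, where $T$ is a locally finite valued tree and $\Pi$ is an admissible group of automorphisms. The tree $T$ is the tree class. Since $K$ is algebraically closed, the valuation of an edge between $i$ and $j$ has the form $(m_{ij},m_{ij})$, and we view it as an $m_{ij}$-fold edge. We put $m_{ij}=0$ if there is no edge.

\begin{proof}[Proof of Theorem \ref{thm:1}(i)]
Choose a $2$-colouring $\varepsilon$ of the vertices of $T$. We label the vertices of $\bZ T$ by the pairs $(n,i)$ with $n\equiv\varepsilon(i)\bmod2$, so that $\tau(n,i)=(n-2,i)$ and the arrows are $(n,i)\to(n+1,j)$ for $j$ adjacent to $i$. Let $f(n,i)$ be the dimension of the corresponding module in $\cC$. The almost split sequences give
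$$\sum_jm_{ij}f(n,j)\le f(n-1,i)+f(n+1,i)\qquad(n\not\equiv\varepsilon(i)).$$
Let $0<z<1$. By Theorem \ref{thm:2}(i) the sums $F_i=\sum_nz^{|n|}f(n,i)$ converge. We multiply the inequality by $z^{|n|}$ and sum over $n$. Since $z^{|n-1|}+z^{|n+1|}\le(z+z^{-1})z^{|n|}$, this gives
$$\sum_jm_{ij}F_j\le(z+z^{-1})F_i.$$
All $F_i$ are positive, so the adjacency matrix of any finite full subgraph of $T$ has spectral radius at most $z+z^{-1}$. Letting $z\to1$, the spectral radius is at most $2$. Hence each finite connected subgraph of $T$ is Dynkin or Euclidean. If $T$ is infinite then all of them are Dynkin, since a Euclidean diagram is not properly contained in any Dynkin or Euclidean diagram. Then $T$ is $A_\infty$, $A_\infty^\infty$ or $D_\infty$.
\end{proof}

\subsection{Middle terms}
We compare lengths in the manner of \cite{BB} and \cite{L}. Recall that an irreducible map between indecomposable modules is a proper monomorphism or a proper epimorphism. Moreover, if $Y$ is not injective then the number of arrows $Y\to Z$ is equal to the number of arrows $Z\to\tau^{-1}Y$.

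\begin{lemma}\label{lem:five}
Assume $\La$ is tame. Then there is no irreducible map $Y_1\oplus\dots\oplus Y_5\to Z$ such that $Z$ and the $Y_i$ are indecomposable, no $Y_i$ is injective, and
$$\sum_{i=1}^5\max(|Z|-|Y_i|,0)\ge3|Z|.$$
\end{lemma}

\begin{proof}
Suppose there is such a map. Let $z=|Z|$ and $w_i=\max(z-|Y_i|,0)$, so that $w_i<z$, and let $y_i'=|\tau^{-1}Y_i|$. The almost split sequence starting in $Y_i$ shows that $y_i'\ge w_i$. There is an irreducible map $Z\to\bigoplus\tau^{-1}Y_i$, and its target has dimension at least $3z$. So the target is not a summand of $Z/\soc Z$, and $Z$ is not injective.

Let $z'=|\tau^{-1}Z|$. Then $z+z'\ge\sum y_i'$, and therefore $z'\ge2z$. We also have
$$z'-y_i'\ge\sum_{j\ne i}w_j-z>0.$$
Hence the irreducible map $\tau^{-1}Y_i\to\tau^{-1}Z$ is a monomorphism, and $\tau^{-1}Y_i$ is not injective. Finally $\sum(z'-y_i')\ge4z'-z\ge3z'$.

This shows that $\bigoplus\tau^{-1}Y_i\to\tau^{-1}Z$ again satisfies the hypotheses. By induction $|\tau^{-n}Z|\ge2^nz$ for all $n\ge0$, which contradicts Theorem \ref{thm:2}(i).
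\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $0\to X\to Y_1\oplus\dots\oplus Y_m\to Z\to0$ be almost split, with $Y_i$ indecomposable and $m\ge5$. The claim is self-dual, so we may assume $|X|\le|Z|$. Then $\sum|Y_i|\le2|Z|$, and any five of the $Y_i$ satisfy the inequality in Lemma \ref{lem:five}. So at most four of them are not injective. An injective $Y_i$ has $|Y_i|>|Z|$, so there is at most one. Hence $m=5$, and we may assume that $Y_5$ is injective.

Now $|Y_1|+\dots+|Y_4|<|X|$. Therefore none of $Y_1,\dots,Y_4$ is projective, and $\sum_{i\le4}(|X|-|Y_i|)>3|X|$. By the dual of Lemma \ref{lem:five}, the module $Y_5$ must be projective.
\end{proof}

\section{Modules with few self-extensions}

\subsection{Quotients by the socle}
Let $\cS$ be the class of modules isomorphic to $E/\soc E$ for some module $E$. It is closed under submodules, since a submodule of $E$ containing $\soc E$ has the same socle as $E$.

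The next result is dual to the finiteness theorem from which Chen, Chen, Wen and Xia \cite{CCWX} deduce that tame algebras have representation dimension at most three. The idea of comparing $\La$ with $\La/J^m$ is theirs. We derive the required estimate from Theorem \ref{thm:soc}.

\begin{proposition}\label{prop:fin}
Assume $\La$ is tame. Then $\cS$ contains only finitely many indecomposable modules, up to isomorphism.
\end{proposition}

\begin{proof}
We use induction on the Loewy length $m$, the case $m=1$ being clear. Let $Z=E/\soc E$ be indecomposable of Loewy length $m\ge2$. Let $Z'=\{z\in Z\mid zJ^{m-1}=0\}$. Then $Z''=Z/Z'$ is non-zero and semisimple.

(a) Let $P\to Z$ be a projective cover with kernel $\Omega$, so that $PJ^m\subseteq\Omega$. Put $W=(PJ^m+\Omega J)/\Omega J$. The module $Z$ is also a module for the tame algebra $\La/J^m$. For this algebra its syzygy is $\Omega/PJ^m$, and we write $\bar\tau Z$ for its translate. By \eqref{eq:soc} we have $|W|=s(\tau Z)-s(\bar\tau Z)$. We apply Theorem \ref{thm:soc} to both algebras, with $k=1$ and $\ell=|Z|$, and obtain
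$$|W|\le4r\sqrt{|Z|}.$$

(b) Lift $P\to Z$ to a map $\phi:P\to E$. Then $\phi^{-1}(\soc E)=\Omega$ and $\phi(\Omega J)=0$. If $p\in P$ and $pJ^m\subseteq\Omega J$, then $\phi(pJ^{m-1})\subseteq\soc E$, so that $pJ^{m-1}\subseteq\Omega$ and $p$ maps into $Z'$. This means that the kernel of the multiplication map $P\to\Hom_K(J^m,W)$ maps into $Z'$. Hence $|Z''|\le|\La|\,|W|$, and in particular $W\ne0$.

(c) By induction, $Z'\cong\bigoplus Y_j^{n_j}$, where the $Y_j$ form a fixed finite list. The class of the extension $Z$ has $n_j$ components in $\Ext^1_\La(Z'',Y_j)$. They are linearly independent, since otherwise a copy of $Y_j$ would split off from $Z$. So $n_j\le\ext(Z'',Y_j)$, and it follows that $|Z|\le C|Z''|$ for a constant $C$ which does not depend on $Z$.

Together these give $|Z|\le4rC|\La|\sqrt{|Z|}$, so $|Z|$ is bounded. Since $W\ne0$, at least one of $\tau Z$ and $\bar\tau Z$ is not isomorphic to $Z$. By (T2), for $\La$ and for $\La/J^m$, there are only finitely many such $Z$.
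\end{proof}

\subsection{A polynomial bound}
We need the following form of B\'ezout's theorem.
\begin{itemize}
\item[(B)] If a subset $\cV$ of an affine space is the zero set of polynomials of degree at most $\delta$, where $\delta\ge1$, then $\cV$ has at most $\delta^c$ irreducible components of codimension $c$.
\end{itemize}
Indeed, take $c$ general linear combinations of the polynomials. Each component of their zero set which is not contained in $\cV$ has codimension $c$. So each component of $\cV$ of codimension $c$ is a component of this zero set. By \cite[Example 12.3.1]{Fu} the zero set has at most $\delta^c$ components.

\begin{proposition}\label{prop:poly}
Assume $\La$ is tame and self-injective, and let $c\ge0$. Consider the indecomposable non-projective modules $M$ with
$$|M|\le d,\qquad M\not\cong\tau M,\qquad\ext(M,M)\le c.$$
The number of their isomorphism classes is bounded by a polynomial in $d$.
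\end{proposition}

\begin{proof}
We call a quantity \emph{small} if it is bounded by a polynomial in $d$ which depends only on $\La$ and $c$.

(a) By Proposition \ref{prop:fin}, the number of possibilities for $N=\soc M$ and $Z=M/\soc M$ is small. We fix $N$ and $Z$, and let $\bE=\Ext^1_\La(Z,N)$, a space of small dimension. Choose cocycles depending linearly on $\xi\in\bE$. This gives exact sequences
$$0\to N\xrightarrow{\ \iota\ }M_\xi\xrightarrow{\ \pi\ }Z\to0,$$
where the $M_\xi$ have a common underlying space, on which $\La$ acts by matrices whose entries have degree at most one in $\xi$.

The group $\Aut N\times\Aut Z$ acts on $\bE$, and it preserves the open set $\bE^\circ=\{\xi\mid\soc M_\xi=N\}$. Two points of $\bE^\circ$ have isomorphic middle terms if and only if they lie in the same orbit. Define
$$\phi_\xi:\End N\oplus\End Z\to\bE,\qquad(f,g)\mapsto f\xi-\xi g.$$
The stabilizer of $\xi$ is open in the kernel of $\phi_\xi$, so the orbit of $\xi$ has dimension $\rk\phi_\xi$.

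(b) We claim that for $\xi\in\bE^\circ$ the orbit has codimension at most $\ext(M_\xi,M_\xi)$. It suffices to show that each $\eta\in\bE$ with $\iota\eta\pi=0$ in $\Ext^1_\La(M_\xi,M_\xi)$ lies in the image of $\phi_\xi$.

For such $\eta$ we have $\eta\pi=\xi h$ for some $h:M_\xi\to Z$. Then $\xi h\iota=0$, so $h\iota$ lifts to a map $N\to M_\xi$. The image of this map lies in $\soc M_\xi=N$, and therefore $h\iota=0$. So $h=g\pi$ with $g\in\End Z$. Now $(\eta-\xi g)\pi=0$, and hence $\eta-\xi g=f\xi$ for some $f\in\End N$.

(c) Let $B$ be the kernel of the multiplication $\La\otimes_K\La\to\La$, and let $\Theta=B\otimes_\La B\otimes_\La\La^*$. Since $\La$ is basic and self-injective, the bimodule $\Theta$ is free as a left module, and $X\otimes_\La\Theta$ is the direct sum of $\tau X$ and a projective module, for any module $X$. The modules $M'_\xi=M_\xi\otimes_\La\Theta$ again have a common underlying space, with matrices of degree at most one in $\xi$. Therefore
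$$\Hom_\La(M_\xi,M'_\xi)\oplus\Hom_\La(M'_\xi,M_\xi)$$
is the kernel of a matrix $\psi_\xi$ of small size, whose entries have degree at most one in $\xi$. The modules $M_\xi$ and $M'_\xi$ have no common indecomposable summand if and only if
\begin{equation}\label{eq:nil}
(gf)^d=0\quad\text{for all }(f,g)\in\ker\psi_\xi.
\end{equation}
This holds for the modules which we are counting. On the other hand, if \eqref{eq:nil} holds then $M_\xi$ has no indecomposable summand $X$ with $X\cong\tau X$. By (T2), the points of $\bE^\circ$ which satisfy \eqref{eq:nil} form finitely many orbits.

(d) The ranks $p=\rk\phi_\xi$ and $q=\rk\psi_\xi$ are constant on orbits, and the number of their possible values is small. We fix $p$ and $q$ belonging to one of our modules. By (b) we have $\dim\bE-p\le c$.

For each choice of $q$ rows and $q+1$ columns of $\psi_\xi$, the signed $q\times q$ minors give a vector supported on these columns, with entries of degree at most $q$ in $\xi$. By Cramer's rule these vectors span $\ker\psi_\xi$ whenever $\rk\psi_\xi=q$. Let $\cV$ be the set of all $\xi\in\bE$ such that
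\begin{itemize}
\item $\rk\phi_\xi\le p$ and $\rk\psi_\xi\le q$;
\item $(gf)^d=0$ for every linear combination $(f,g)$ of these vectors.
\end{itemize}
Then $\cV$ is the zero set of polynomials of degree at most $\delta=\max(p+1,q+1,2dq)$, and $\delta$ is small.

Let $\cU$ be the open set of $\xi\in\bE^\circ$ with $\rk\psi_\xi\ge q$.  The points of $\cV\cap\cU$ satisfy \eqref{eq:nil}. So $\cV\cap\cU$ is covered by finitely many orbits of dimension at most $p$, and each component of $\cV$ which meets $\cU$ has dimension at most $p$. The orbit belonging to any of our modules with ranks $p,q$ lies in $\cV\cap\cU$ and has dimension $p$. Hence its closure is a component of $\cV$. Distinct orbits have distinct closures, so by (B) there are at most $\delta^c$ such orbits.
\end{proof}

\section{Components of tree class $A_\infty$}

\subsection{Notation}\label{ssec:Ainf}
A component of tree class $A_\infty$ is either a tube or is isomorphic to $\bZ A_\infty$. In this section we suppose that $\La$ is tame and has a stable component $\cC\cong\bZ A_\infty$. We assume that $\La$ is self-injective or that $\cC$ is regular.

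Label the modules in $\cC$ as $X[i,j]$ for integers $i\le j$, so that $\tau X[i,j]=X[i+1,j+1]$ and the modules $X[i,i]$ lie at the end of the component. We put $X[i+1,i]=0$. Only finitely many almost split sequences ending in $\cC$ have a middle summand outside $\cC$, or end in a simple module. After shifting the indices we may therefore assume that for $-1\le i\le j$ the module $X[i,j]$ is not simple, and that the almost split sequence ending in it is
\begin{equation}\label{eq:mesh}
0\to X[i+1,j+1]\to X[i,j+1]\oplus X[i+1,j]\to X[i,j]\to0.
\end{equation}
Both the dimension and the function $s$ are additive on these sequences. With $h(i)=s(X[i,i])$ we get
\begin{equation}\label{eq:add}
s(X[i,j])=h(i)+\dots+h(j),\qquad s(\tau X[i,j])-s(X[i,j])=h(j+1)-h(i).
\end{equation}

\subsection{Nested modules}
We will apply Theorem \ref{thm:soc} to a direct sum of many modules from $\cC$. The point is that its endomorphism algebra has small Loewy length.

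\begin{lemma}\label{lem:nested}
Let $n\ge1$ and $q=2n-2$, and let
$$Y=\bigoplus_{a=0}^{n-1}X[a,q-a],\qquad X=X[-1,q].$$
Then $(\rad\End Y)^{|X|}=0$.
\end{lemma}

\begin{proof}
(a) By comparing dimensions, the irreducible maps $X[i+1,q]\to X[i,q]$ are injective. They give a chain of submodules
$$X=X^{-1}\supset X^0\supset\dots\supset X^{q+1}=0$$
with $X^i\cong X[i,q]$. We may identify $X[i,j]$ with $X^i/X^{j+1}$ in such a way that, for $j<q$, the maps in \eqref{eq:mesh} are the canonical ones, up to sign. This follows by descending induction on $j$, and for fixed $j$ by descending induction on $i$. Namely, the two canonical maps starting in $X[i+1,j+1]$ are irreducible by induction. So together they form a minimal left almost split map, and its cokernel is $X^i/X^{j+1}$.

(b) Let $0\le i\le j\le q$. Assume $N$ is indecomposable, and $N\not\cong X[i,j']$ for $i\le j'<j$. We claim that each non-isomorphism $f:X[i,j]\to N$ extends to $X[i-1,j]$.

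The map $f$ factors through the left almost split map
$$X[i,j]\to X[i-1,j]\oplus X[i,j-1],$$
say with components $f_1$ and $f_2$. By induction on $j$, the map $f_2$ extends to $X[i-1,j-1]$. We compose this extension with the projection from $X[i-1,j]$ and add $f_1$. The result extends $f$.

Dually, let $-1\le i\le j<q$, and assume $N$ is indecomposable with $N\not\cong X[i',j]$ for $i\le i'\le j$. Then each map $N\to X[i,j]$ lifts to $X[i,j+1]$.

(c) Let $f:X[a,b]\to X[a',b']$ be a non-isomorphism between two of the summands of $Y$, so that $a+b=a'+b'=q$. If $a'<a$ then $b'>b$. So we can apply the first part of (b) repeatedly, and extend $f$ to $X[-1,b]$. By the second part, this extension lifts to a map $X[-1,b]\to X[a',q]$. We obtain an endomorphism
$$\hat f:X\to X/X^{b+1}\to X^{a'}\subset X.$$
It is not surjective, so it lies in $\rad\End X$. It maps $X^a$ into $X^{a'}$ and $X^{b+1}$ to zero, and it induces $f$ on the subquotients.

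Hence any composite of $|X|$ such maps $f$ is induced by an element of $(\rad\End X)^{|X|}=0$. The radical of $\End Y$ consists of the matrices of such maps, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:log}
There is a constant $C$ such that, for each $j\ge1$, at least $2^j$ of the modules $X[i,i]$ have dimension at most $Cj^2$.
\end{proposition}

\begin{proof}
Let $H(n)=h(0)+\dots+h(n-1)$, and take $Y$ and $X$ as in Lemma \ref{lem:nested}. By \eqref{eq:add} we have
$$s(\tau Y)-s(Y)=H(2n)-2H(n)\qquad\text{and}\qquad|X|\le|\La|\,(h(-1)+H(2n)).$$
We apply Theorem \ref{thm:soc} to $Y$, with $k=n$ and $\ell=|X|$. This gives a constant $C_1$ such that, for all $n$,
$$H(2n)-2H(n)\le C_1\sqrt{n\,H(2n)}.$$
So the averages $m_j=2^{-j}H(2^j)$ satisfy $m_{j+1}-m_j\le C_1\sqrt{m_{j+1}}$. By \eqref{eq:sqrt} we have $m_j=O(j^2)$. At least half of the indices $0\le i<2^{j+1}$ satisfy $h(i)\le2m_{j+1}$, and for these $|X[i,i]|\le2|\La|m_{j+1}$.
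\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}(ii)]
Suppose $\La$ is tame and self-injective, and $\cC\cong\bZ A_\infty$. The modules $X[i,i]$ are pairwise non-isomorphic and form one $\tau$-orbit. Since $\tau$ is a triangle equivalence of the stable module category, $\ext(X[i,i],X[i,i])$ does not depend on $i$. By Proposition \ref{prop:poly}, the number of these modules of dimension at most $Cj^2$ is bounded by a polynomial in $j$. This contradicts Proposition \ref{prop:log}.
\end{proof}

\section{Algebras without loops}

At a vertex without a loop, the bound in Theorem \ref{thm:soc} can be made independent of $\ell$. The extra ingredient is a version of the regularity lemma of Ivanyos, Qiao and Subrahmanyam \cite{IQS}. As in \cite{IQS} and \cite{DM}, it is proved with a division algebra.

\begin{lemma}\label{lem:div}
Let $\fr$ be a nilpotent algebra of operators on a finite-dimensional space $W$, and let $b\ge1$. Then all parts of the generic type of $M_b(\fr)$ on $W^b$ are divisible by $b$.
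\end{lemma}

\begin{proof}
It suffices to show that for each $i$ the maximal rank $\rho$ of $\gamma^i$, for $\gamma\in M_b(\fr)$, is divisible by $b$. There is a field $F\supseteq K$ which has a central division algebra $\Delta$ of dimension $b^2$. For example, take the ring of central quotients of the skew polynomial ring $K(x_1,\dots,x_b)[y;\sigma]$, where $\sigma$ permutes the $x_i$ cyclically.

We have $\Delta\otimes_F\bar F\cong M_b(\bar F)$, and extending scalars to $\bar F$ does not change $\rho$. Since $F$ is infinite, $\fr\otimes_K\Delta$ is Zariski dense in $\fr\otimes_KM_b(\bar F)$. So it contains some $\gamma$ for which $\gamma^i$ has rank $\rho$. Now $\gamma^i$ is a matrix over $\Delta$. Row and column operations over $\Delta$ make it diagonal with entries $0$ and $1$, and hence its rank over $\bar F$ is a multiple of $b$.
\end{proof}

\begin{proposition}\label{prop:four}
Assume $\La$ is tame and $S$ is simple with $\Ext^1_\La(S,S)=0$. Then for every indecomposable module $M$,
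$$|\hom(S,\tau M)-\hom(S,M)|\le4.$$
\end{proposition}

\begin{proof}
We use the notation of \ref{ssec:not}, with $k=1$. Since $\Ext^1_\La(S,S)\cong(\fm/\fm^2)^*$, we have $\fm=\fm^2$. Let $\Omega_1=(\Omega:\fm)$. Then $\Omega_1\fm=\Omega_1\fm^2=\Omega\fm$, and the $R$-module $W=\Omega_1/\Omega\fm$ contains $U$, with quotient $V$.

Each subspace $L$ with $\Omega^b\fm\subseteq L\subseteq\Omega_1^b$ is a submodule, and it satisfies
\begin{equation}\label{eq:recover}
(L:\fm)=\Omega_1^b.
\end{equation}
Indeed, $\Omega_1^b\fm\subseteq L$. Conversely, if $p\fm\subseteq L$ then $p\fm=p\fm^2\subseteq\Omega_1^b\fm\subseteq\Omega^b$.

Let $b$ be even. Let $\mu$ and $\lambda$ be the generic types of $M_b(\fr)$ on $U^b$ and on $W^b$, and let $O$ be the open set where both are attained. By Lemma \ref{lem:div} all $\mu_i$ and $\lambda_i$ are divisible by $b$. Let $\cX$ be the set of pairs $(\gamma,L)$ with $\gamma\in O$ such that $L/\Omega^b\fm$ is a $\gamma$-invariant subspace of $W^b$ of type $\lambda/2$. By Lemma \ref{lem:type}, condition (a) of Lemma \ref{lem:count} holds with $e=\sum\lambda_i^2/4$.

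Suppose $(\gamma,L)$ and $(g^{-1}\gamma g,g^{-1}L)$ both lie in $\cX$. By \eqref{eq:recover}, $g$ preserves $\Omega_1^b$, and hence also $\Omega_1^b\fm=\Omega^b\fm$. So $g\Omega^b/\Omega^b\fm$ is a $\gamma$-invariant subspace of $W^b$ of type $\mu$. Therefore condition (b) holds with $e'=\sum\mu_i(\lambda_i-\mu_i)$. Lemma \ref{lem:count} now gives
$$b^2+b|P|\ \ge\ \frac14\sum_i(2\mu_i-\lambda_i)^2\ \ge\ \frac b4\sum_i|2\mu_i-\lambda_i|\ \ge\ \frac{b^2}{4}\,|u-v|.$$
The second step holds because each $2\mu_i-\lambda_i$ is a multiple of $b$, and the last because $\sum(2\mu_i-\lambda_i)=b(u-v)$. Letting $b\to\infty$ we get $|u-v|\le4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
By Proposition \ref{prop:four} we have $s(\tau M)\le s(M)+4r$ for each indecomposable module $M$. Hence $|\tau^nM|=O(n)$ for $n\to\infty$. The case $n\to-\infty$ follows by passing to $\La^{\rm op}$.

Suppose there is a regular component isomorphic to $\bZ A_\infty$. With the notation of \ref{ssec:Ainf}, we get from \eqref{eq:add} that
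$$h(j+1)-h(0)=s(\tau X[0,j])-s(X[0,j])\le4r\qquad\text{for all }j\ge0.$$
So the infinitely many modules $X[j,j]$ with $j\ge0$ have bounded dimension. None of them is fixed by $\tau$, and this contradicts (T2).
\end{proof}

\end{document}
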